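\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\df}{\operatorname{def}}
\newcommand{\reg}{\operatorname{reg}}

\title{Central Idempotent Measures on Locally Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
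\maketitle

\begin{abstract}
We extend Cohen's idempotent theorem to the centre of the measure algebra of
an arbitrary locally compact group. Every central idempotent measure $\mu$ is
a finite signed sum of measures $d_\sigma\overline{\chi_\sigma}\,m_H$, where
$H$ is a compact subgroup and $\sigma$ is an irreducible representation of
$H$. The number of summands, their degrees, and the number of conjugates of
each summand are bounded in terms of $\|\mu\|$ alone. In particular, $\mu$ has
compact support. For connected groups such a description goes back to Rider
and to Greenleaf, Moskowitz and Rothschild. The uniform bound appears to be
new even for finite groups. The proof shares its outline with Carenini's equivariant splitting
argument for integer-valued kernels, but treats kernels with matrix values.
\end{abstract}

\section{Introduction}

\subsection{A decomposition problem for measures}

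Cohen's idempotent theorem \cite{Cohen} can be read in two ways. It says that
an idempotent measure on a locally compact abelian group is a finite signed
sum of measures $\overline\chi\,m_H$, where $m_H$ is the Haar probability
measure of a compact subgroup and $\chi$ is a character. It also says that a
$0/1$-valued Fourier--Stieltjes transform is a finite signed sum of indicators
of open cosets. Without commutativity, these readings become different
problems.

The second concerns functions under pointwise multiplication, and it is well
understood. Host \cite{Host} extended it to all locally compact groups, and
Carenini \cite{Car} recently bounded the number of cosets by an exponential
in the fourth power of the norm.

The first concerns measures under convolution. Some restriction is needed
here, since an idempotent can be deformed by conjugating it with invertible
measures, and it need not have compact support \cite{Rudin}. The rigid objects
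are the \emph{central} idempotents. Such a measure acts as $0$ or as $1$ in
each irreducible representation, so it determines a subset of the unitary dual
$\widehat G$. The problem is to say which measures, or equivalently which
subsets, occur.

Rider solved this problem for the unitary groups \cite{Rider70}, and then for
all compact connected groups and certain product groups \cite{Rider73}.
Greenleaf, Moskowitz and Rothschild \cite{GMR} treated connected locally
compact groups. In these cases a central idempotent is built from Haar
measures of compact \emph{normal} subgroups. Rider observed that this
description fails for disconnected groups. For example, if $\Z/2\Z$ acts on
$\T^2$ by exchanging the coordinates, then
$$
m_{\T\times\{1\}}+m_{\{1\}\times\T}-m_{\T^2}
$$
is a central idempotent on $\T^2\rtimes\Z/2\Z$ whose singular part lives on
two non-normal circles. To the best of our knowledge, the problem has remained
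open for general compact groups. We solve it here for all locally compact
groups.

Our proof shares its outline with \cite{Car}, which builds on work of Goh and Hatami
\cite{GH} and of Beke, Goh, Hatami, Jaffe and Naylor \cite{BGHJN}. There, a
martingale estimate produces near-constant families, averaging over such a
family gives a split into pieces of smaller norm, and the splits are iterated
equivariantly. The theorem of \cite{Car} does not itself apply to our problem.
The natural kernel on $\widehat G\times\widehat G$ records the action of $\mu$
on $\pi\otimes\pi'$, and its values are projections rather than integers. The
main ingredients here are a spectral gap forced by integrality, and an
argument that extracts a scalar split from matrix-valued averages.

\subsection{Elementary measures and the master theorem}

Let $M(G)$ be the convolution algebra of finite complex Radon measures on $G$,
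with the total variation norm and unit $\delta$. For a unitary representation
$\pi$, put $\pi(\mu)=\int\pi(g)\,d\mu(g)$. A measure is \emph{central} if it is
invariant under conjugation, or equivalently if it lies in the centre of
$M(G)$. If $\mu$ is central and $\pi$ is irreducible, then $\pi(\mu)$ is a
scalar, which we denote by $\widehat\mu(\pi)$.

Idempotence is lost on taking differences, so we work with a larger class.

\begin{definition}[Integral measure]
\label{def:integral}
A central measure $\mu$ is \emph{integral} if $\widehat\mu(\pi)\in\Z$ for
every $\pi\in\widehat G$.
\end{definition}

The building blocks are the minimal central idempotents of compact subgroups.

\begin{definition}[Elementary measure]
Let $H\le G$ be compact, and let $\sigma\in\widehat H$ have character
$\chi_\sigma$ and dimension $d_\sigma$. The measure
$$
e_\sigma=d_\sigma\overline{\chi_\sigma}\,m_H
$$
is called \emph{elementary}, and $d_\sigma$ is its \emph{degree}.
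\end{definition}

In any unitary representation, $e_\sigma$ acts as the projection onto the
$\sigma$-isotypic subspace for $H$. It need not be central in $M(G)$. As the
example above suggests, the right substitute for centrality is that it should
have few conjugates. Our main technical result proves this for compact groups,
while allowing extra symmetry.

\begin{theorem}[Equivariant decomposition]
\label{thm:master}
For every $M>0$ there is an integer $L=L(M)$ with the following property. Let
$G$ be a compact group, and let $\Gamma$ be a group of continuous
automorphisms of $G$ containing the inner ones. Let $\mu$ be a
$\Gamma$-invariant integral measure with $\|\mu\|\le M$. Then
$$
\mu=\sum_{i=1}^{\ell}s_i\,e_{\sigma_i},\qquad \ell\le L,\quad s_i\in\{-1,1\},
$$
where each $e_{\sigma_i}$ is elementary, has degree at most $L$, and has a
$\Gamma$-orbit of size at most $L$.
\end{theorem}

Repetitions are allowed, and the subgroup may vary from one summand to the
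next. Two choices of $\Gamma$ give the applications.

\subsection{Inner automorphisms: compact and finite groups}

Taking $\Gamma$ to be the group of inner automorphisms answers the question
for compact groups. Since $L$ does not depend on the group, the answer also
has content for finite groups.

\begin{corollary}[Finite groups]
\label{cor:finite}
Let $G$ be finite, and let $\mu$ be a central idempotent of $\C[G]$ whose
coefficients have absolute sum at most $M$. Then $\mu$ is a signed sum of at
most $L(M)$ elementary measures, each with degree at most $L(M)$ and with at
most $L(M)$ conjugates.
\end{corollary}

\subsection{The conjugation action: locally compact groups}

We shall prove that a central integral measure on a locally compact group is
carried by a compact normal subgroup. The ambient group acts on that subgroup
by automorphisms which need not be inner, and Theorem~\ref{thm:master} applies
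to this action.

\begin{theorem}[Central idempotent theorem]
\label{thm:main}
Let $G$ be a locally compact group, and let $\mu$ be a central integral
measure with $\|\mu\|\le M$; for instance, $\mu$ may be a central idempotent.
Then $\mu$ is supported on a compact normal subgroup. It is a signed sum of at
most $L(M)$ elementary measures, each with degree at most $L(M)$ and with at
most $L(M)$ conjugates in $G$.
\end{theorem}

This yields an exact analogue of the coset ring. If an elementary measure $e$
has finitely many conjugates, their sum $e^G$ is central. Call a subset of
$\widehat G$ \emph{basic} if it is a level set of $\widehat{e^G}$ for some
such $e$. When $G$ is compact and $e=e_\sigma$, this means prescribing the
proportion of $\pi$ that is $\sigma$-isotypic.

\begin{corollary}[The Boolean algebra]
\label{cor:boolean}
Let $G$ be locally compact and $E\subseteq\widehat G$. There is a central
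measure $\mu$ with $\widehat\mu=\1_E$ if and only if $E$ belongs to the
Boolean algebra generated by the basic sets.
\end{corollary}

\subsection{Proof strategy}

Let $G$ be compact. We may assume that the support of $\mu$ generates a dense
subgroup. We regard a representation as a table whose columns are the group
elements and whose rows are linear functionals on matrices. The argument has
four steps.

\begin{enumerate}[label=(\arabic*)]
\item \textbf{A spectral gap.} A representation that is nearly trivial on
average over $|\mu|$ must be trivial, because tensoring with it cannot move
the integers $\widehat\mu(\pi)$ by a small amount. This is
Lemma~\ref{lem:gap}.

\item \textbf{Near-constant cells.} A martingale estimate divides the columns
into boundedly many cells on which every row is nearly constant on average.
Averaging over cells separates the representation into a regular part and a
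diffuse remainder. If the remainder vanishes, the spectral gap bounds the size
of the representation. These are Proposition~\ref{prop:decomp} and
Lemma~\ref{lem:terminal}.

\item \textbf{A norm-decreasing split.} The regular part is multiplicative,
and centrality forces its absolute values to commute. If the remainder does
not vanish, diagonalizing them gives a scalar function $h$ for which $h\mu$
and $(1-h)\mu$ are asymptotically integral and both have smaller norm. This is
Section~\ref{sec:split}.

\item \textbf{An equivariant recursion.} A single split may break the
symmetry, so we use all splits at once. They form a finite lattice on which
$\Gamma$ acts. Its proper members are handled by induction on the norm, and
the part of $\mu$ outside them is small by steps (2) and (3). This is
Section~\ref{sec:recursion}.
\end{enumerate}

Section~\ref{sec:lc} passes to locally compact groups, and
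Section~\ref{sec:comparison} compares the result with earlier work.

\section{Integral elements and the spectral gap}
\label{sec:gap}

\subsection{Integral elements}

Call an element $a$ of a unital Banach algebra \emph{integral} if
$\exp(2\pi i a)=1$. Irreducible unitary representations separate the points of
$M(G)$, so for central measures this agrees with
Definition~\ref{def:integral}. For the same reason, a central integral measure
is self-adjoint. Its variation $|\mu|$ is therefore central and symmetric.

\begin{lemma}[Rigidity]
\label{lem:rigid}
In a unital Banach algebra the following hold.
\begin{enumerate}[label=(\roman*)]
\item The difference of two commuting integral elements is integral.
\item An integral element of norm less than $1$ is zero.
\item If $\|\exp(2\pi ia)-1\|\le\eta\le1/2$, then the closed unital algebra
generated by $a$ contains an integral element $b$ with $\|a-b\|\le\eta$.
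\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. The entire function $F(z)=(e^{2\pi iz}-1)/z$ has no
zero in the open unit disc. So in (ii), $F(a)$ is invertible and $aF(a)=0$.
For (iii), take $b=a-(2\pi i)^{-1}\log\exp(2\pi ia)$, with the logarithm given
by its power series at $1$.
\end{proof}

We shall also form central combinations of integral measures that do not
commute with one another. These have bounded denominators.

\begin{lemma}[Denominators]
\label{lem:denom}
Let $G'$ be an open normal subgroup of index at most $q$ in a locally compact
group $G$. Let $a_1,\dots,a_k$ be integral elements of $M(G)$, each invariant
under conjugation by $G'$. If $\nu=\sum c_ja_j$ is central and $c_j\in\Z$, then
for each $\pi\in\widehat G$ there is a positive integer $r\le q$ with
$r\widehat\nu(\pi)\in\Z$.
\end{lemma}

\begin{proof}
The finite group $G/G'$ acts by conjugation on the commutant $\mathcal C$ of
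$\pi(G')$, and it fixes only scalars. Averaging therefore defines a state on
$\mathcal C$, whose value on every nonzero projection is at least $1/q$. Hence
$\mathcal C$ is a direct sum of matrix algebras whose sizes add up to some
$r\le q$. Let $\operatorname{Tr}$ be the sum of their usual traces. Each
$\pi(a_j)$ lies in $\mathcal C$ and has integer eigenvalues, so
$r\widehat\nu(\pi)=\sum c_j\operatorname{Tr}\pi(a_j)\in\Z$.
\end{proof}

\subsection{The spectral gap}

The \emph{support group} of a measure is the closed subgroup generated by its
support. A symmetric probability measure $\lambda$ has \emph{gap $\kappa$} if
$\rho(\lambda)\le1-\kappa$ for every unitary representation $\rho$ with no
nonzero invariant vector. In that case, for any $\rho$ and any vector $x$ with
invariant component $x_0$,
\begin{equation}
\label{eq:poincare}
\int\|\rho(g)x-x\|^2\,d\lambda(g)\ge2\kappa\|x-x_0\|^2 .
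\end{equation}

\begin{lemma}[Integrality forces a gap]
\label{lem:gap}
Let $\mu\ne0$ be a central integral measure on a locally compact group $G$,
with support group $G$. Then $p=|\mu|/\|\mu\|$ has gap $1/(2\|\mu\|^2)$.
\end{lemma}

\begin{proof}
Suppose not. The operator $\rho(p)$ is self-adjoint and commutes with
$\rho(G)$. Restricting to a spectral subspace, we obtain a nonzero
representation $\rho$ without invariant vectors such that $\rho(p)\ge1-t$,
where $2t\|\mu\|^2<1$.

Let $\reg$ be the left regular representation, and put
$$
a=(\rho\otimes\reg)(\mu),\qquad b=1\otimes\reg(\mu).
$$
Both operators are integral. They commute, because $\mu$ is central and so $b$
commutes with every $\rho(g)\otimes\reg(g)$. For a unit vector $\zeta$,
Cauchy--Schwarz gives
\begin{align*}
\|(a-b)\zeta\|
&\le\|\mu\|\int\big\|\big((\rho(g)-1)\otimes1\big)\zeta\big\|\,dp(g)\\
&\le\|\mu\|\,\big(2\langle((1-\rho(p))\otimes1)\zeta,\zeta\rangle\big)^{1/2}
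\le\|\mu\|\sqrt{2t}<1 .
\end{align*}
Thus $a=b$ by Lemma~\ref{lem:rigid}. The regular representation is faithful on
$M(G)$, so the measure $\langle(\rho(\cdot)-1)\xi,\xi'\rangle\,\mu$ vanishes
for all vectors $\xi,\xi'$. By continuity, $\rho(g)=1$ on the support of
$\mu$, and hence on $G$. This is a contradiction.
\end{proof}

Passing to the support group plays the role that discarding duplicate columns
plays in \cite{Car}. The lemma says that no near-duplicates survive.

\section{The martingale bound and near-constant cells}
\label{sec:martingale}

\subsection{Querying rows}

Let $v$ be a bounded measurable map from a probability space to a
finite-dimensional real Hilbert space. For a finite partition $\cP$, write
$v_\cP$ for the conditional expectation of $v$. Put
$$
\|v\|_\square=\sup_{\|x\|\le1}\int|\langle v,x\rangle| .
$$
Thus $\|v-v_\cP\|_\square$ is small when every row $\langle v,x\rangle$ is
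nearly constant on the cells of $\cP$, on average.

The next lemma resembles the martingale and near-constancy steps
in \cite[Sections 4 and 5]{Car}. It is also a version of the energy increment
of Frieze and Kannan \cite{FK}. We repeatedly compare a row with a threshold,
and orthogonality limits the depth of the resulting tree.

\begin{lemma}[Near-constant cells]
\label{lem:cells}
Suppose that $\|v\|\le1$ pointwise. For every $\eta>0$, every finite partition
$\cP$ has a refinement $\cQ$ with
$$
|\cQ|\le2^{1/\eta^2}|\cP|,\qquad\|v-v_\cQ\|_\square\le\eta .
$$
\end{lemma}

\begin{proof}
Start with $\cQ_0=\cP$, and write $v_t=v_{\cQ_t}$. If
$\|v-v_t\|_\square>\eta$, choose a unit vector $x$ witnessing this. Let
$\varepsilon\in\{-1,1\}$ be the sign of $\langle v-v_t,x\rangle$, and form
$\cQ_{t+1}$ by dividing each cell according to $\varepsilon$. Since
$\varepsilon$ is constant on the new cells,
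$$
\eta<\int\varepsilon\langle v-v_t,x\rangle
=\int\varepsilon\langle v_{t+1}-v_t,x\rangle\le\|v_{t+1}-v_t\|_{L^2}.
$$
The martingale increments $v_{t+1}-v_t$ are orthogonal, and
$\|v_t\|_{L^2}\le1$. So there are at most $1/\eta^2$ steps.
\end{proof}

\subsection{Regular and diffuse fields}

We shall prove Theorem~\ref{thm:master} by studying a sequence of
counterexamples. Fix a free ultrafilter on $\mathbb N$. From now on, limits in
$n$ are taken along it, and ``for most $n$'' means for all $n$ in one of its
members. We use the following \emph{diagonal choice} twice. If, for each $j$,
a condition $C(j,n)$ holds for most $n$, then there are $j(n)\to\infty$ such
that $C(j(n),n)$ holds for most $n$. Indeed, take the largest $j\le n$ that
works.

Let $X_n$ be probability spaces, and let $N_n$ be finite-dimensional
$C^*$-algebras with faithful tracial states $\tau_n$. We regard $N_n$ as a real
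Hilbert space with inner product $\operatorname{Re}\tau_n(b^*a)$ and norm
$\|\cdot\|_2$. A \emph{field} is a sequence of measurable maps
$F_n:X_n\to N_n$, uniformly bounded in operator norm. Put
$$
\|F\|=\lim\Big(\int\|F_n\|_2^2\Big)^{1/2},
$$
and write $F\equiv F'$ if $\|F-F'\|=0$.

\begin{definition}[Regular and diffuse]
A field $F$ is \emph{simple} if the number of values of $F_n$ is bounded
independently of $n$. It is \emph{regular} if it can be approximated in
$\|\cdot\|$ by simple fields. It is \emph{diffuse} if
$\lim\|F_n\|_\square=0$.
\end{definition}

Regular fields are closed under sums, products and adjoints. Diffuse fields
are closed under sums and adjoints. Conditional expectation is the best
approximation on a given partition, so if $F$ is regular and $\epsilon>0$,
there are partitions $\cP=(\cP_n)$ of bounded size with
$\|F-F_\cP\|<\epsilon$.

\begin{proposition}[Decomposition of a field]
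\label{prop:decomp}
Every field $F$ can be written $F=\Pi+R$, with $\Pi$ regular and $R$ diffuse.
The summands are unique up to $\equiv$. One may take $\Pi_n$ to be a
conditional expectation of $F_n$, so that $\|F\|^2=\|\Pi\|^2+\|R\|^2$.
\end{proposition}

\begin{proof}
A diffuse field is asymptotically orthogonal to every simple field, and hence
to every regular field. This proves uniqueness.

For existence, assume that $F$ is bounded by $1$. Lemma~\ref{lem:cells} gives
successively finer partitions $\cP_n^1,\cP_n^2,\dots$, with $|\cP_n^j|$ bounded
in terms of $j$, whose conditional expectations $\Pi_n^j$ satisfy
$\|F_n-\Pi_n^j\|_\square\le1/j$. The numbers $a_j=\|\Pi^j\|^2$ increase to a
limit $a$. Make a diagonal choice $j(n)\to\infty$ such that
$$
\Big|\int\|\Pi_n^{j(n)}\|_2^2-a_{j(n)}\Big|\le\frac1{j(n)}
$$
for most $n$, and put $\Pi_n=\Pi_n^{j(n)}$. Then $F-\Pi$ is diffuse. Also
$\|\Pi-\Pi^j\|^2=a-a_j\to0$, so $\Pi$ is regular.
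\end{proof}

\section{From a spectral gap to a nonzero remainder}
\label{sec:terminal}

We next show that a large representation cannot be regular in the presence of
a gap. The reason is that conjugation nearly permutes the finitely many values
of an approximant. Many elements of the group must then nearly commute with
the whole representation.

Let $G$ be compact, and let $\Lambda\subseteq\widehat G$ consist of $m$
representations of a common dimension $d$. Put
\begin{equation}
\label{eq:u}
N=\bigoplus_{\pi\in\Lambda}M_d(\C),\qquad u(g)=\bigoplus_{\pi\in\Lambda}\pi(g),
\end{equation}
and give $N$ the average of the normalized traces on its summands.

\begin{lemma}[The terminal case]
\label{lem:terminal}
Let $\lambda$ be a central symmetric probability measure on $G$ with gap
$\kappa$, and put $\epsilon=\sqrt\kappa/6$. Suppose that $u$ is within
$\epsilon$, in $L^2(\lambda)$, of its conditional expectation on a partition
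with $k$ cells. Then $md^2$ is bounded in terms of $k$ and $\kappa$.
\end{lemma}

\begin{proof}
Write the conditional expectation as $S=\sum_iz_i\1_{P_i}$, where the $z_i$
are contractions. Norms of functions in this proof are taken in
$L^2(\lambda)$.

We first bound $d$. Put $\alpha_y(x)=u(y)xu(y)^*$. Since
$\alpha_y(u(g))=u(ygy^{-1})$ and $\lambda$ is central, $\alpha_yS$ is within
$2\epsilon$ of the function $g\mapsto S(ygy^{-1})$. Let $f_y(i)$ be the first
index $j$ minimizing $\|\alpha_yz_i-z_j\|_2$. Then
$$
\Big\|\alpha_yu-\sum_iz_{f_y(i)}\1_{P_i}\Big\|\le3\epsilon .
$$
There are at most $k^k$ maps $f_y$, so $f_y$ is constant on a Borel set $Y$ of
Haar measure at least $k^{-k}$. For $y,y'\in Y$ we have
$\|\alpha_yu-\alpha_{y'}u\|\le6\epsilon$. In terms of $x=u(y^{-1}y')$, this says
$$
\int\|\alpha_gx-x\|_2^2\,d\lambda(g)\le36\epsilon^2=\kappa .
$$
The invariant vectors of $\alpha$ form the centre of $N$. By
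\eqref{eq:poincare}, the central component of $x$ has squared norm at least
$1/2$; that is,
$$
\frac1m\sum_{\pi\in\Lambda}\frac{|\chi_\pi(y^{-1}y')|^2}{d^2}\ge\frac12 .
$$
Integrate over $y'\in Y$ against Haar measure. Since
$\int|\chi_\pi|^2\,dm_G=1$, we obtain $d^2\le2k^k$.

We now bound $m$. At least half of the representations $\pi\in\Lambda$ are
within $\sqrt2\,\epsilon$ of the corresponding component $S^\pi$ of $S$. The
$k$-tuples of contractions in $M_d(\C)$ form a compact set. So if $m$ is large
in terms of $k$, $d$ and $\epsilon$, two of these representations satisfy
$\|z_i^\pi-z_i^{\pi'}\|_2\le\epsilon$ for all $i$. Then
$\|\pi-\pi'\|^2\le16\epsilon^2<2\kappa$. However, the representation
$x\mapsto\pi(g)x\pi'(g)^*$ has no nonzero invariant vector. Applying
\eqref{eq:poincare} to the identity matrix gives $\|\pi-\pi'\|^2\ge2\kappa$, a
contradiction.
\end{proof}

\section{The local norm-decreasing split}
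\label{sec:split}

Throughout this section, $G_n$ are compact groups and $\lambda_n$ are central
symmetric probability measures with a common gap $\kappa>0$, such that
\begin{equation}
\label{eq:conv}
\lambda_n*\lambda_n\le4\lambda_n .
\end{equation}
Products of measures are Radon products. By centrality and symmetry, the maps
\begin{equation}
\label{eq:braid}
(g,g')\mapsto(gg'g^{-1},g),\qquad(g,g')\mapsto(g^{-1},gg'g^{-1})
\end{equation}
preserve $\lambda_n\times\lambda_n$. When the index $n$ is omitted from a
scalar integral, its limit is meant.

\subsection{Weights}

Let $\cM$ be the Banach algebra of bounded sequences $a_n\in M(G_n)$, modulo
those with $\lim\|a_n\|=0$. Let $\cL\subseteq\cM$ consist of the elements that
have a representative with $|a_n|\le C\lambda_n$ for some constant $C$. By
\eqref{eq:conv}, $\cL$ is a subalgebra.

\begin{definition}[Weight]
For a sequence $h$ of Borel functions $h_n:G_n\to[0,1]$, put
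$$
\df(h)=\Big(\iint|h(gg')-h(g)h(g')|^2\,d\lambda(g)\,d\lambda(g')\Big)^{1/2}.
$$
We call $h$ a \emph{weight} if $\df(h)=0$.
\end{definition}

Weights are an asymptotic version of the positive generalized characters of a
measure algebra. Products of weights are weights. So are the powers $h^t$ for
$t>0$, since $s\mapsto s^t$ is uniformly continuous on $[0,1]$. The use of
these powers below is classical in the commutative theory \cite{Taylor}.

\begin{lemma}[A weight gives a split]
\label{lem:weight}
Let $\mu\in\cL$ be integral and central in $\cM$, and let $h,h'$ be weights.
Then multiplication by $h$ is an algebra endomorphism of $\cL$, and both
$h\mu$ and $h\mu-hh'\mu$ are integral. Moreover $h\mu=\1_W\mu$, where
$W_n=\{h_n>1/2\}$.
\end{lemma}

\begin{proof}
For $a,b\in\cL$ we have
$$
\|h(a*b)-(ha)*(hb)\|\le\iint|h(gg')-h(g)h(g')|\,d|a|(g)\,d|b|(g')=0 .
$$
Multiplication by $h$ is also contractive on $\cM$. Applying it to the power
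series for $\exp(2\pi ia)-1$ shows that it preserves integral elements of
$\cL$. Since $\mu$ is central, $\mu-h'\mu$ is integral, and hence so is
$h(\mu-h'\mu)$.

In particular, $h^s\mu-h^t\mu$ is integral whenever $0<s<t$. The map
$t\mapsto h^t\mu$ is norm continuous on $(0,\infty)$, so it is constant by
Lemma~\ref{lem:rigid}(ii). Thus $\int h(1-h)\,d|\mu|=0$, which gives the last
assertion.
\end{proof}

The norms of $h\mu$ and $(1-h)\mu$ add up to $\|\mu\|$, and each is either zero
or at least $1$. A nontrivial split therefore lowers the norm by at least $1$.

\subsection{Constructing a weight}

We now show that a large spectrum always produces a nontrivial weight.

\begin{proposition}[Splitting]
\label{prop:split}
Let $\nu_n$ be central measures representing an element $\nu\in\cL$, and put
$E_n=\{\pi\in\widehat{G_n}:\widehat{\nu_n}(\pi)\ne0\}$. Suppose that
$|\widehat{\nu_n}|\ge1/q$ on $E_n$ for most $n$, where $q$ is fixed, and that
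$$
\lim\sum_{\pi\in E_n}d_\pi^2=\infty .
$$
Then there is a weight $h$ with $h\nu\ne0$ and $\int(1-h)\,d\lambda>0$.
\end{proposition}

\begin{proof}
We can choose $\Lambda_n\subseteq E_n$ consisting of $m_n$ representations of
a common dimension $d_n$, with $m_nd_n^2\to\infty$. Indeed, either the
dimensions in $E_n$ are unbounded in the limit and one representation
suffices, or they are bounded and the pigeonhole principle applies.

Define $N_n$ and $u_n$ by \eqref{eq:u}. Then $u$ is a field on
$(G_n,\lambda_n)$. Write $u=\Pi+R$ as in Proposition~\ref{prop:decomp}, with
$\Pi$ contraction-valued. By Lemma~\ref{lem:terminal}, $u$ is not regular, so
\begin{equation}
\label{eq:r}
r:=\|R\|^2=1-\|\Pi\|^2>0 .
\end{equation}

\emph{The regular part is multiplicative.} Consider $u(gg')$ as a field on
$G_n\times G_n$. By \eqref{eq:conv}, the field $\Pi(gg')$ is regular and
$R(gg')$ is diffuse. On the other hand,
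$$
u(gg')=\Pi(g)\Pi(g')+\big[R(g)u(g')+\Pi(g)R(g')\big].
$$
The first term is regular. The bracket is diffuse: use
$\langle R(g)u(g'),x\rangle=\langle R(g),xu(g')^*\rangle$ and integrate first
in $g$, and treat the other summand in the same way. Uniqueness in
Proposition~\ref{prop:decomp} gives the first of the identities
\begin{equation}
\label{eq:mult}
\Pi(gg')\equiv\Pi(g)\Pi(g'),\qquad\Pi(g^{-1})\equiv\Pi(g)^* .
\end{equation}
The second follows by applying uniqueness to $u(g)=u(g^{-1})^*$.

\emph{Its absolute values commute.} Since $gg'=(gg'g^{-1})g$, the first map in
\eqref{eq:braid} gives
$$
\Pi(g)\Pi(g')\equiv\Pi(gg'g^{-1})\Pi(g).
$$
Substituting the second map in \eqref{eq:braid} into this identity gives
$$
\Pi(g^{-1})\Pi(gg'g^{-1})\equiv\Pi(g')\Pi(g^{-1}).
$$
Put $T=\Pi^*\Pi$. The last two identities and \eqref{eq:mult} imply that
$T(g)\Pi(g')\equiv\Pi(g')T(g)$. Hence
$T(gg')\equiv\Pi(g')^*T(g)\Pi(g')\equiv T(g')T(g)$. Taking adjoints, we obtain
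\begin{equation}
\label{eq:T}
T(gg')\equiv T(g)T(g')\equiv T(g')T(g).
\end{equation}

\emph{Passing to scalars.} Let $(N,\tau)$ be the tracial ultraproduct of the
$(N_n,\tau_n)$. It consists of the operator-norm bounded sequences modulo
those with $\lim\|a_n\|_2=0$, and it is a finite von Neumann algebra.

Fix $\epsilon>0$. The field $T$ is regular, so it is within $\epsilon$ of a
conditional expectation $S=\sum_{i=1}^kt_i\1_{P_i}$. Set $t_i=0$ on cells of
limiting measure zero. We regard the $t_i$ as positive contractions in $N$.
They commute, as one sees by integrating \eqref{eq:T} over $P_i\times P_j$. Let
$\omega$ be their joint spectral distribution on $[0,1]^k$ with respect to
$\tau$. For $z\in[0,1]^k$, define a sequence of scalar functions by
$$
h_z=\sum_{i=1}^kz_i\1_{P_i}.
$$
We claim that, for small $\epsilon$, some $h_z$ nearly has all the required
properties.

First, \eqref{eq:conv} and \eqref{eq:T} give
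$\|S(gg')-S(g)S(g')\|\le4\epsilon$. Expand the square of this norm according
to the cells containing $g$, $g'$ and $gg'$. The result is
$$
\int\df(h_z)^2\,d\omega(z)=\|S(gg')-S(g)S(g')\|^2\le16\epsilon^2 .
$$
Consequently
\begin{equation}
\label{eq:one}
\omega\{z:\df(h_z)>\sqrt\epsilon\}\le16\epsilon .
\end{equation}

Second, the $\omega$-average of $\int h_z\,d\lambda$ is
$\int\tau(S)\,d\lambda=\int\tau(T)\,d\lambda=1-r$, by \eqref{eq:r}. Hence
\begin{equation}
\label{eq:two}
\omega\Big\{z:\int(1-h_z)\,d\lambda\ge r/2\Big\}\ge r/2 .
\end{equation}

Third, represent $\nu$ by measures dominated by $C\lambda_n$. Since $R$ is
diffuse, the element $u(\nu)=(u_n(\nu_n))$ of $N$ equals $\int\Pi\,d\nu$. Each
$u_n(\nu_n)$ is block scalar, with entries of modulus at least $1/q$. For any
projection $w\in N$, Cauchy--Schwarz therefore gives
\begin{align*}
q^{-2}\tau(w)\le\|u(\nu)w\|_2^2
&\le C\int\tau(T(g)w)\,d|\nu|(g)\\
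&\le C\Big(\int\tau(S(g)w)\,d|\nu|(g)+C\epsilon\,\tau(w)^{1/2}\Big).
\end{align*}
Put $c=1/(2Cq^2)$, and let $w$ be the joint spectral projection for the set of
$z$ with $\int h_z\,d|\nu|<c$. The last inequality yields
$2c\,\tau(w)\le c\,\tau(w)+C\epsilon\,\tau(w)^{1/2}$. Thus
\begin{equation}
\label{eq:three}
\omega\Big\{z:\int h_z\,d|\nu|<c\Big\}\le(C\epsilon/c)^2 .
\end{equation}

The constants $r$, $c$ and $C$ do not depend on $\epsilon$. By
\eqref{eq:one}--\eqref{eq:three}, for every sufficiently small $\epsilon$ there
is a $z$ with
$$
\df(h_z)\le\sqrt\epsilon,\qquad\int(1-h_z)\,d\lambda\ge r/2,\qquad
\int h_z\,d|\nu|\ge c .
$$
A diagonal choice as $\epsilon\to0$ gives a weight satisfying the last two
inequalities.
\end{proof}

\section{The equivariant recursion}
\label{sec:recursion}

We prove Theorem~\ref{thm:master} by induction on $M$ in steps of $1/2$. For
$M<1$, Lemma~\ref{lem:rigid}(ii) gives $\mu=0$. Suppose that the theorem holds
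for $M-1/2$ and fails for $M$. Choose counterexamples
$(G_n,\Gamma_n,\mu_n)$ with $\|\mu_n\|\le M$, the $n$th of which has no
decomposition with $L=n$.

The support group of $\mu_n$ is $\Gamma_n$-invariant. The equation
$\exp(2\pi i\mu_n)=\delta$ holds in its measure algebra as well. We may
therefore assume that the support group is $G_n$. Put
$$
p_n=\frac{|\mu_n|}{\|\mu_n\|},\qquad
\lambda_n=\sum_{j\ge1}\frac6{\pi^2j^2}\,p_n^{*j}.
$$
These measures are symmetric and $\Gamma_n$-invariant. We have
$|\mu_n|\le2M\lambda_n$, and $\lambda_n$ has gap $1/(4M^2)$ by
Lemma~\ref{lem:gap}. The inequality
$$
\frac1{i^2j^2}\le\frac2{(i+j)^2}\Big(\frac1{i^2}+\frac1{j^2}\Big)
$$
gives \eqref{eq:conv}. So Section~\ref{sec:split} applies, and $\mu=(\mu_n)$ is
an integral element of $\cL$ that is central in $\cM$.

\subsection{The lattice of splits}

Identify two sequences of Borel sets if the limiting $|\mu_n|$-measure of
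their symmetric difference is zero. Let $\cW$ be the family of classes $W$ for
which $\1_W\mu=h\mu$ for some weight $h$. By Lemma~\ref{lem:weight}, every
weight gives a member of $\cW$. The family contains $\emptyset$ and the whole
space $\Omega=(G_n)$, and it is closed under intersections. Lemmas
\ref{lem:weight} and \ref{lem:rigid} also give
\begin{equation}
\label{eq:separated}
|\mu|(W\setminus W')\in\{0\}\cup[1,M]\qquad(W,W'\in\cW).
\end{equation}

\begin{lemma}
The family $\cW$ is finite.
\end{lemma}

\begin{proof}
By \eqref{eq:separated}, a strictly increasing chain has at most $M+1$ members.
If $W'$ and $W''$ are distinct minimal members strictly containing $W$, then
$W'\cap W''=W$. The sets $W'\setminus W$ and $W''\setminus W$ are then disjoint,
so there are at most $M$ such minimal members. Every member of $\cW$ is reached
from $\emptyset$ in at most $M$ of these steps.
\end{proof}

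Fix representatives $W_n$ for the members of $\cW$, taking $\Omega_n=G_n$. Any
sequence $\gamma_n\in\Gamma_n$ carries weights to weights, and so it permutes
$\cW$. It follows that
$$
\sup_{\gamma\in\Gamma_n}\ \max_{W\in\cW}\ \min_{W'\in\cW}\
|\mu_n|(\gamma W_n\,\triangle\,W'_n)\longrightarrow0,
$$
since otherwise we could choose a sequence $\gamma_n$ witnessing the failure.
Together with \eqref{eq:separated}, this shows that, for most $n$, sending $W$
to the minimizing $W'$ defines an action of $\Gamma_n$ on $\cW$ that preserves
inclusions. We write it as $W\mapsto\gamma W$.

Let $K_{W,n}\le G_n$ consist of the elements whose inner automorphisms fix $W$.
For most $n$,
$$
K_{W,n}=\{y:|\mu_n|(yW_ny^{-1}\,\triangle\,W_n)<1/2\}.
$$
This subgroup is open, because conjugation acts continuously on
$L^1(|\mu_n|)$. Its index is at most $|\cW|$, and
$\gamma K_{W,n}=K_{\gamma W,n}$.

\subsection{One step of the recursion}

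The pieces $\1_W\mu$ are only asymptotically integral. To use the inductive
hypothesis we must replace them by exact central measures on subgroups.

\begin{lemma}[Exact pieces]
\label{lem:exact}
For most $n$ and every $W\in\cW$ there is a central integral measure
$\mu_{W,n}$ on $K_{W,n}$ such that
$$
\|\mu_{W,n}-\1_{W_n}\mu_n\|\to0,\qquad
\gamma\mu_{W,n}=\mu_{\gamma W,n}\quad(\gamma\in\Gamma_n).
$$
Moreover $\mu_{\Omega,n}=\mu_n$, and $\|\mu_{W,n}\|\le M-1/2$ if $W\ne\Omega$.
\end{lemma}

\begin{proof}
Let $h$ be a weight giving $W$. Applying multiplicativity to both
factorizations $gg'=(gg'g^{-1})g$, and using \eqref{eq:braid}, we find that
$$
\iint h(g)\,|h(g')-h(gg'g^{-1})|\,d\lambda(g)\,d\lambda(g')=0 .
$$
Replace $\lambda$ by the smaller measure $|\mu|/(2M)$, and then $h$ by $\1_W$.
This gives
$$
\int_W|\mu|(W\,\triangle\,g^{-1}Wg)\,d|\mu|(g)=0 .
$$
Outside $K_{W,n}$ the integrand is at least $1/2$. Hence
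$|\mu_n|(W_n\setminus K_{W,n})\to0$.

Restrict $\1_{W_n}\mu_n$ to $K_{W,n}$ and average it under conjugation by
$K_{W,n}$. Both operations change it by $o(1)$ in norm. The result $a_n$ is
central in $M(K_{W,n})$, and $\|\exp(2\pi ia_n)-\delta\|\to0$ because
$\1_W\mu$ is integral. Lemma~\ref{lem:rigid}(iii) now provides $\mu_{W,n}$.

By Lemma~\ref{lem:rigid}(i) and (ii), this is the only central integral measure
on $K_{W,n}$ at distance less than $1/2$ from $\1_{W_n}\mu_n$. Uniqueness gives
equivariance and the identity $\mu_{\Omega,n}=\mu_n$. The norm bound follows
from \eqref{eq:separated}.
\end{proof}

We remove the proper pieces by M\"obius inversion. Define integers $c_W$ by
$$
c_\Omega=1,\qquad\sum_{W\supseteq V}c_W=0\quad(V\in\cW,\ V\ne\Omega),
$$
and put
\begin{equation}
\label{eq:nu}
\nu_n=\sum_{W\in\cW}c_W\,\mu_{W,n}.
\end{equation}
The action of $\Gamma_n$ preserves inclusions, so $c_{\gamma W}=c_W$. Thus
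$\nu_n$ is $\Gamma_n$-invariant, and in particular central.

\begin{lemma}[The remainder is small]
\label{lem:remainder}
There is a constant $D$ such that, for most $n$, the set
$E_n=\{\pi:\widehat{\nu_n}(\pi)\ne0\}$ satisfies $\sum_{\pi\in E_n}d_\pi^2\le D$.
\end{lemma}

\begin{proof}
Each atom of the finite Boolean algebra generated by $\cW$ lies in a smallest
member $V$ of $\cW$. On that atom, $\sum c_W\1_W$ equals $1$ if $V=\Omega$ and
$0$ otherwise. Therefore $\nu=(\nu_n)$ is the restriction of $\mu$ to the
complement of all the proper members of $\cW$. In particular $\nu\in\cL$.

The subgroup $G_n'=\bigcap_WK_{W,n}$ is open and normal, with index at most
$q=|\cW|!$. Lemma~\ref{lem:denom}, applied to \eqref{eq:nu}, shows that
$|\widehat{\nu_n}|\ge1/q$ on $E_n$.

If the conclusion fails, Proposition~\ref{prop:split} gives a weight $h$ with
$h\nu\ne0$ and $\int(1-h)\,d\lambda>0$. Let $W\in\cW$ be the corresponding set.
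If $W\ne\Omega$, then $h\nu=\1_W\nu=0$, which is false. So $h\mu=\mu$, and
hence $hp=p$. Multiplication by $h$ is an endomorphism of $\cL$, so it fixes
every $p^{*j}$. It therefore fixes $\lambda$, which is also false.
\end{proof}

\subsection{Proof of the master theorem}

The transform of $\nu_n$ may have denominators. To obtain a signed sum, we cut
each term of \eqref{eq:nu} down by a common idempotent.

\begin{proof}[Proof of Theorem~\ref{thm:master}]
Work with an $n$ for which the preceding conclusions hold, and omit it from the
notation. Let $\Sigma\subseteq\widehat{G'}$ be the set of irreducible
constituents of the restrictions $\pi|_{G'}$ with $\pi\in E$. Put
$$
f=\sum_{\sigma\in\Sigma}e_\sigma .
$$
This is a $\Gamma$-invariant idempotent supported on $G'$, and
$\sum_{\sigma\in\Sigma}d_\sigma^2\le D$. It acts as the identity in each
$\pi\in E$, so $\nu*f=\nu$. Consequently \eqref{eq:nu} gives the exact identity
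\begin{equation}
\label{eq:final}
\mu=\sum_{W\in\cW}c_W\,(\mu_W*f)-\sum_{W\ne\Omega}c_W\,\mu_W .
\end{equation}

Let $\Gamma_W\le\Gamma$ be the stabilizer of $W$. It has index at most $|\cW|$,
preserves $K_W$ and $\mu_W$, and induces every inner automorphism of $K_W$. For
$W\ne\Omega$, the inductive hypothesis applies to $\mu_W$ with this action. It
expresses $\mu_W$ as a signed sum of boundedly many elementary measures, of
bounded degree and with bounded $\Gamma_W$-orbits. Their $\Gamma$-orbits are
larger by a factor of at most $|\cW|$.

For the first sum in \eqref{eq:final}, regard $f$ as a central idempotent on
$K_W$. It has a continuous density, so $f=\sum_{\theta\in\Theta}e_\theta$ for a
finite $\Gamma_W$-invariant set $\Theta\subseteq\widehat{K_W}$. Comparing
densities at the identity gives
$$
\sum_{\theta\in\Theta}d_\theta^2=[K_W:G']\sum_{\sigma\in\Sigma}d_\sigma^2\le qD .
$$
Now $\mu_W*f=\sum_{\theta\in\Theta}\widehat{\mu_W}(\theta)\,e_\theta$, and the
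coefficients are integers of absolute value at most $M$. This too is a signed
sum of boundedly many elementary measures, with bounded degrees and bounded
$\Gamma$-orbits.

None of these bounds depends on $n$. For most $n$, this contradicts the choice
of $\mu_n$, and the induction is complete.
\end{proof}

Corollary~\ref{cor:finite} is the case in which $G$ is finite and $\Gamma$
consists of the inner automorphisms.

\section{The conjugation action of a locally compact group}
\label{sec:lc}

\subsection{Why the support group is compact}

Lemma~\ref{lem:gap} holds without compactness, and it gives the support group
a form of property (T). We combine it with amenability. The next lemma is a
special case of the argument of Bader, Duchesne and L\'ecureux for amenable
invariant random subgroups \cite{BDL}. We include the proof, which needs no
countability assumption.

\begin{lemma}
\label{lem:amenable}
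If a locally compact group $G$ is the support group of a central probability
measure $p$, then $G$ is amenable.
\end{lemma}

\begin{proof}
Let $G$ act continuously and affinely on a nonempty compact convex subset $C$
of a locally convex space. We must find a fixed point. By Zorn's lemma, assume
that $C$ has no proper nonempty compact convex invariant subset.

For $g\in G$, the set $C_g$ of points fixed by $g$ is compact and convex, and it
is nonempty by the Markov--Kakutani theorem. For a continuous affine function
$\phi:C\to\R$, put
$$
s_\phi(g)=\max_{C_g}\phi,\qquad s(\phi)=\int s_\phi\,dp .
$$
The function $s_\phi$ is upper semicontinuous. The functional $s$ is sublinear
and satisfies $s(\phi)\le\max_C\phi$. By Hahn--Banach it dominates a linear
functional, and a linear functional dominated by $\max_C$ is evaluation at a
point of $C$. Hence
$$
B=\{x\in C:\phi(x)\le s(\phi)\text{ for every }\phi\}
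$$
is nonempty. It is compact and convex. It is also invariant, since $p$ is
central and $yC_g=C_{ygy^{-1}}$. Therefore $B=C$.

It follows that $s_\phi=\max_C\phi$ almost everywhere. By upper
semicontinuity, equality holds on the whole support of $p$. Since $\phi$ is
arbitrary, $C_g=C$ for every $g$ in that support. So $G$ acts trivially on $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $\mu\ne0$, and let $H$ be its support group. This is a closed normal
subgroup, and $\mu$ is central and integral in $M(H)$. Put $p=|\mu|/\|\mu\|$.

By Lemma~\ref{lem:amenable}, $H$ is amenable. The Hulanicki--Reiter theorem
\cite[Appendix G]{BHV} says that its regular representation then has almost
invariant vectors, so $1$ lies in the spectrum of $\reg(p)$. By
Lemma~\ref{lem:gap}, $L^2(H)$ contains a nonzero invariant vector. Thus $H$ has
finite Haar measure and is compact. Now apply Theorem~\ref{thm:master} to $H$,
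with $\Gamma$ the group of automorphisms induced by conjugation in $G$.
\end{proof}

\subsection{The Boolean algebra}

\begin{proof}[Proof of Corollary~\ref{cor:boolean}]
Let $e$ be elementary with finitely many conjugates. Its stabilizer is closed
and has finite index, so an open normal subgroup of finite index fixes all
these conjugates. By Lemma~\ref{lem:denom}, the bounded function
$\widehat{e^G}$ takes only finitely many values. The indicator of each level
set is therefore the transform of a polynomial in $e^G$. Transforms of central
idempotents are closed under Boolean operations, which proves one direction.

Conversely, suppose that $\widehat\mu=\1_E$. Write $\mu=\sum s_ie_i$ as in
Theorem~\ref{thm:main}, and let $t_i$ be the number of conjugates of $e_i$.
Conjugation acts on all these conjugates through a finite quotient of $G$.
Averaging over that quotient gives $\mu=\sum(s_i/t_i)\,e_i^G$. Hence $E$ is a
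finite union of intersections of level sets of the functions
$\widehat{e_i^G}$.
\end{proof}

\section{A consequence, and a comparison with earlier results}
\label{sec:comparison}

The bound on the number of conjugates is most restrictive for groups with no
proper subgroups of small index.

\begin{corollary}[Simple groups]
For every $M$, and every sufficiently large non-abelian finite simple group
$G$, a central idempotent of norm at most $M$ is one of $0$, $\delta$, $m_G$
and $\delta-m_G$.
\end{corollary}

\begin{proof}
If $|G|>L(M)!$, then every summand in Corollary~\ref{cor:finite} is central.
Its support group is normal, so the summand is either $\delta$ or $e_\sigma$
with $\sigma\in\widehat G$. In the second case $d_\sigma\le L(M)$, and Jordan's
theorem on finite linear groups makes $\sigma$ trivial once $G$ is large
enough. So the idempotent lies in the span of $\delta$ and $m_G$.
\end{proof}

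We finish by placing Theorem~\ref{thm:main} beside the earlier results and
recording its limits.

\begin{itemize}
\item For abelian groups it is Cohen's theorem \cite{Cohen}, with the
uniformity first established by Green and Sanders \cite{GS}. Their work and
\cite{Car} give explicit bounds, which we do not improve. The non-abelian
theorems in \cite{Host,Car} concern pointwise idempotents in the
Fourier--Stieltjes algebra, so they address a different problem.

\item If $G$ is connected, a measure with finitely many conjugates is central.
All our summands are then central, and we recover the description due to Rider
\cite{Rider73} and to Greenleaf, Moskowitz and Rothschild \cite{GMR}. The
additional information in this case is a bound that is independent of the
group.

\item Compactness of the support was known for connected groups \cite{GMR} and
for groups with small invariant neighbourhoods \cite{MM,Rider71}.
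Theorem~\ref{thm:main} gives it for every locally compact group.

\item Lowering the norm by taking limits of characters is the basis of the
proof of Cohen's theorem by Amemiya and It\^o \cite{AI}, which Rider also
followed. In that argument the limits remain integer-valued. For general
groups they become operator-valued. Equation~\eqref{eq:T} recovers scalar
functions from them, and the lattice $\cW$ accounts for the non-normal
subgroups that can result.

\item Our proof uses an ultrafilter and gives no explicit value of $L(M)$. It
also says nothing about non-central idempotents, since centrality is essential
both in Lemma~\ref{lem:gap} and in \eqref{eq:T}.
\end{itemize}

\end{document}
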